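\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wick}[1]{{:}e^{#1}{:}}
\newcommand{\disk}{\mathrm{disk}}
\newcommand{\GD}{G_{\mathrm{Dir}}}

\title{The Schwarzian limit of Liouville Quantum Gravity on the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

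\begin{abstract}
We prove that Schwarzian field theory, the boundary description of Jackiw--Teitelboim gravity, is a scaling limit of Liouville Quantum Gravity, as predicted in the physics literature. Consider the quantum disk with coupling constant $\gamma$, boundary length $\ell$ and cosmological constant $\mu$. If $\gamma\to0$ and $\frac12\pi^{3/2}\gamma^3\ell\sqrt\mu\to\sigma^2$, then its normalized boundary length measure converges in law, modulo M\"obius transforms, to the Schwarzian measure with parameter $\sigma^2$. With a bulk insertion, the limit is the Schwarzian theory with a conical defect, and every angle in $(0,2\pi)$ is obtained.
\end{abstract}

\noindent{\bf Key words or phrases:} Liouville Quantum Gravity, Schwarzian field theory, JT gravity, Gaussian multiplicative chaos, BPZ equation, semiclassical limit.

\tableofcontents

\section{Introduction}

Schwarzian field theory is a model of a random diffeomorphism $\phi$ of the circle $\R/\Z$. Physicists define it by a path integral with action
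\begin{equation}\label{schw}
S(\phi)=\frac1{\sigma^2}\int_0^1\Big(\frac12\Big(\frac{\phi''}{\phi'}\Big)^2-2\pi^2\phi'^2\Big)\,dt .
\end{equation}
A probabilist will recognize the first term: it says that $\ln\phi'$ is a Brownian bridge, up to an additive constant. The second term is a weight, tuned so that the action is unchanged when $\phi$ is composed with a M\"obius transform of the unit disk $\D$. The quotient by this symmetry is a finite measure \cite{BS,BLW}. In physics, it describes the low energy regime of the Sachdev--Ye--Kitaev model and the boundary of Jackiw--Teitelboim (JT) gravity \cite{SW,SSS}.

Liouville Quantum Gravity (LQG) also produces a random parametrization of the circle. It describes a random metric $e^{\gamma X}|dw|^2$ on $\D$ through the action
\begin{equation}\label{liouv}
\frac1{4\pi}\int_\D|\nabla X|^2+\frac Q{2\pi}\int_{\partial\D}X+\mu\int_\D e^{\gamma X},\qquad Q=\frac2\gamma+\frac\gamma2,
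\end{equation}
and was constructed by Huang, Rhodes and Vargas \cite{HRV}. Fix the total boundary length $\int_{\partial\D}e^{\gamma X/2}$ to be $\ell$ and travel along the circle at constant speed for this length. The result is a random homeomorphism. It is far rougher than a Schwarzian one, since the length measure is singular with respect to the Lebesgue measure.

\medskip
Classical geometry suggests why the two objects should be related. Take $\mu=1/(\pi\gamma^2)$. For small $\gamma$ the action \eqref{liouv} forces the metric to have curvature close to $-1$, and at fixed $\ell$ the minimizer is a round hyperbolic disk. When $\ell$ is large, this disk fills most of the hyperbolic plane and it becomes cheap to deform. A formal expansion shows that reparametrizing its boundary by $\phi$ costs the action \eqref{schw} with $\sigma^2=\pi\gamma^2\ell/2$. So if $\ell$ grows like $\gamma^{-2}$, the bulk should freeze while the parametrization of the boundary remains random.

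\medskip
This paper turns the prediction into a theorem. We work in the regime
\begin{equation}\label{regime}
\gamma\to0,\qquad \tfrac12\pi^{3/2}\gamma^3\ell\sqrt\mu\to\sigma^2\in(0,\infty).
\end{equation}
We show that the boundary length measure of the quantum disk converges in law to the Schwarzian measure (Theorem~\ref{th:disk}). We also insert a vertex operator of weight $Q-2\theta/\gamma$ at the origin, with $\theta\in(0,1)$. The limit is then the Schwarzian theory with a cone angle $2\pi\theta$, in which $2\pi^2$ is replaced by $2\pi^2\theta^2$ in \eqref{schw} (Theorem~\ref{th:cone}). These are all the weights allowed by the Seiberg bounds at fixed length. The difficulty is one of precision: the free energy is of order $\gamma^{-4}$, and the Schwarzian action is a term of order $1$ in it.

Our starting point is the main idea of \cite{HRV}. There, area and length are two Gaussian multiplicative chaos (GMC) measures of a single Neumann free field. Insertions act on both by Girsanov shifts, and integrating out the constant mode leaves a homogeneous functional of the two measures. This description makes sense up to the boundary, so a bulk insertion can be moved onto the circle. We do so with the insertion $e^{-\gamma X/2}$, in the presence of an arbitrary test function of the length measure. In the bulk it solves a second order equation, whose source term is a variation of the test function. On the circle it becomes the chaos $e^{-\gamma X/2}dx$, which is the quantum version of $\phi'^2dt$. Green's formula links the two and gives, in the limit, the integration by parts formula of Schwarzian theory. The action never has to be expanded.

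\subsection{On the relation with earlier works}

\subsubsection*{The predictions}
Saad, Shenker and Stanford \cite{SSS} observed that JT gravity should be a limit of Liouville gravity. Mertens and Turiaci \cite{MT} computed the disk amplitudes at fixed length and recovered Schwarzian amplitudes in the limit, including those with the defects of \cite{MT2}. See also \cite{ST,BMY}. These works compare exact formulas or expand actions formally. Another degenerate limit of Liouville theory, on a cylinder, was proposed in \cite{MTV} and is not treated here. Bauerschmidt, Losev and Wildemann \cite{BLW}, who constructed the Schwarzian measure rigorously, point to the connection with probabilistic Liouville theory as a question to be explored.

\subsubsection*{Rigorous semiclassical limits}
The limit $\gamma\to0$ has been studied on the sphere \cite{LRV}, on surfaces with boundary \cite{Cer2} and for unit area quantum disks \cite{FT}. In those regimes the limiting geometry is deterministic. The formula of Ang, Remy and Sun \cite{ARS} gives the partition function in the regime \eqref{regime}, but says nothing about the distribution of length along the circle. Ang \cite{Ang} recently obtained flat JT gravity at finite cutoff as a limit of discrete disks, which is a different model. To our knowledge, no convergence in law from LQG to Schwarzian theory was known.

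\subsubsection*{Borrowed tools}
Proving BPZ equations by Gaussian integration by parts goes back to \cite{KRV}; see \cite{Cer3} for boundary Ward identities. Remy \cite{Remy} fused the same degenerate insertion with the boundary, for $\mu=0$ and without test function. The principle that Schwarzian measures are characterized by their behavior under diffeomorphisms is due to \cite{BLW}. We prove a version of it for measures that are not known in advance to come from diffeomorphisms. Reaching the disk by letting the cone angle tend to $2\pi$ is an idea of \cite{BS,BLW}. To implement it in LQG we adapt Ahlfors' proof of the Schwarz lemma \cite{Ahl}.

\section{Background and preliminary results}

Throughout the paper
$$h=\gamma^2/4,$$
and $h$ is assumed small. We identify $\partial\D$ with $\T=\R/2\pi\Z$. For a measure $M$ we write $M(f)=\int f\,dM$ and $|M|=M(1)$. Let $\mathcal P$ be the compact space of probability measures on $\T$ with the weak topology, and $\mathcal P_0$ the subspace of measures without atoms.

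\subsection{Free field and Gaussian multiplicative chaos}
Under $\P$, let $X$ be the Neumann free field on $\D$ with covariance $G(z,w)=-\ln(|z-w||1-z\bar w|)$. Write $\wick{\beta X}$ for the GMC $e^{\beta X-\beta^2\E[X^2]/2}$; see \cite{RV} for its construction and for Kahane's convexity inequality. We use two measures on the circle and one in the disk,
$$L=\wick{\gamma X/2}\,dx,\qquad N=\wick{-\gamma X/2}\,dx,\qquad A=(1-|w|^2)^{-2h}\,\wick{\gamma X}\,d^2w .$$
Thus $L$ and $A$ are the quantum length and area, normalized as in \cite{ARS}. The Girsanov theorem gives $\E[L(dx)\Theta(X)]=\E[\Theta(X+\frac\gamma2G(x,\cdot))]\,dx$, and similar formulas for $N$ and $A$.

\subsection{LQG with fixed boundary length}\label{sec:fixed}
Following \cite{HRV}, the Liouville field with an insertion of weight $\alpha$ at $0$ is $X+\alpha G(\cdot,0)+c$, under the measure $e^{(\alpha-Q)c}dc\,d\P$ weighted by $\exp(-\mu\times\text{area})$. Set
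$$s=\frac2\gamma(Q-\alpha),\qquad A_s=|w|^{-\gamma\alpha}A=|w|^{2h(s-1)-2}A,\qquad m=\mu\ell^2,\qquad a_s=\frac{m|A_s|}{|L|^2}.$$
The boundary length is $\ell$ when $e^{\gamma c/2}=\ell/|L|$. Up to a constant, the theory with boundary length $\ell$ is therefore the measure
\begin{equation}\label{nus}
\nu_s(F)=\E\big[F\,|L|^se^{-a_s}\big],\qquad Z_s=\nu_s(1).
\end{equation}
It is finite for $0<s<1/h$. We study the random measures
$$\rho=L/|L|\in\mathcal P_0,\qquad \eta=|L|\,N .$$

For $\alpha=\gamma$, that is $s=1/h-1$, the origin is a typical point for the area. Removing the resulting bias gives the quantum disk of \cite{DMS} (see \cite{Cer1,AHS,ARS}), here with length $\ell$ and cosmological constant $\mu$:
$$\nu_{\disk}(F)=\nu_{1/h-1}\big(F\,|L|^2/|A_{1/h-1}|\big),\qquad Z_{\disk}=\nu_{\disk}(1).$$
Its observables are the M\"obius invariant functions $F$.

We will need conformal covariance once, in the following form (\cite[Theorem 3.5]{HRV}, stated for measures in \cite{AHS} and \cite[Section 2.2]{ARS}). Let $\psi_w$ be the M\"obius involution exchanging $0$ and $w$. Let ${\rm LF}^w$ be the law of $X+\gamma G(\cdot,w)+c$ under $(1-|w|^2)^{-2h}e^{(\gamma-Q)c}dc\,d\P$. Then, as laws of the pair of area and length measures,
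\begin{equation}\label{cov}
{\rm LF}^w=(1-|w|^2)^{-2}(\psi_w)_*{\rm LF}^0 .
\end{equation}

\subsection{Exact formulas}
\begin{theorem}[\cite{Remy} and {\cite[Theorem 1.2]{ARS}}]\label{th:exact}
Let $0<s<1/h$. Then
$$\E|L|^s=(2\pi)^s\,\Gamma(1-hs)\,\Gamma(1-h)^{-s}.$$
Under the probability measure proportional to $|L|^s\,d\P$, the variable $|A_s|/|L|^2$ has the inverse gamma law with shape $s$ and scale $1/(4\sin\pi h)$.
\end{theorem}

Put $\xi=\sqrt{m/\sin\pi h}$ and $D=\pi\xi/\Gamma(1-h)$, and let $K_s=\frac12\int_\R e^{st-\xi\cosh t}dt$ be the Bessel function evaluated at $\xi$. The theorem gives
\begin{equation}\label{Z}
Z_s=\frac{2D^s\,\Gamma(1-hs)K_s}{\Gamma(s)},\qquad Z_{\disk}=\frac{4D^{1/h}K_{1/h}}{\Gamma(1/h-1)},\qquad \frac{\nu_s\big((2a_s/\xi)^j\big)}{Z_s}=\frac{K_{s-j}}{K_s}.
\end{equation}
The regime \eqref{regime}, in which all our limits are taken, reads
$$h\to0,\qquad h^2\xi\to\tau:=\sigma^2/4\pi^2 .$$
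Rescaling $t$ by $\sqrt\xi$ in the integral shows that, uniformly for $s=O(1/h)$,
\begin{equation}\label{K}
K_s\sim\sqrt{\pi/2\xi}\;e^{-\xi+s^2/2\xi}.
\end{equation}

\subsection{Schwarzian measures}
Let $B$ be a Brownian bridge on $[0,1]$ with variance $\sigma^2$ per unit time, and let $\Theta$ be independent and uniform on $\R/\Z$. Let $\M_0$ be the law of $\phi(t)=\Theta+\int_0^te^B/\int_0^1e^B$. For real $\theta^2\le1$, set
$$d\M_\theta=\exp\Big(\frac{2\pi^2\theta^2}{\sigma^2}\int_0^1\phi'^2\,dt\Big)\,d\M_0 .$$
We view $\M_\theta$ as a measure on $\mathcal P_0$ through $\rho=(2\pi\phi)_*dt$.

For any $\rho\in\mathcal P$, let $\rho'$ be the density of its absolutely continuous part, and set
$$\eps=1/\rho',\qquad H(I)=\int_I\eps\,dx,\qquad H=H(\T).$$
If $\rho=(2\pi\phi)_*dt$ then $H=4\pi^2\int\phi'^2$. Replacing $\rho$ by $\chi_*\rho$, for a smooth diffeomorphism $\chi$ of $\T$, changes $\int f\eps$ into $\int(f\circ\chi)\chi'^2\eps$. In this notation, Theorems 1--4 of \cite{BLW} contain the following.

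\begin{theorem}[\cite{BLW}]\label{th:BLW}
For every smooth orientation preserving diffeomorphism $\chi$, with Schwarzian derivative $\mathcal S\chi$, and every $F\ge0$,
\begin{equation}\label{chvar}
\M_\theta(F)=\M_\theta\Big(F(\chi_*\rho)\exp\Big\{\frac1{\sigma^2}\int\Big[\mathcal S\chi+\frac{\theta^2}2(\chi'^2-1)\Big]\eps\,dx\Big\}\Big).
\end{equation}
For $\theta^2<1$ the total mass is $|\M_\theta|=\frac{\pi\theta}{\sin\pi\theta}e^{\theta^2/2\tau}$. The measure $\M_1$ is M\"obius invariant, and its quotient by the M\"obius group is finite.
\end{theorem}

We call this quotient, normalized to have mass one, the \emph{Schwarzian measure} with parameter $\sigma^2$.

\section{The Schwarzian limit with a conical point}

\subsection{Statement and main estimates}
In this section $\theta\in(0,1)$ is fixed and $s=\theta/h$, so that $\alpha=Q-2\theta/\gamma$. We write $\bP_\theta=\nu_s/Z_s$, and $\bE_\theta$ or $\bE$ for its expectation.

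\begin{theorem}{\bf (Conical Schwarzian limit)}\label{th:cone}
In the regime \eqref{regime}, the law of $\rho$ under $\bP_\theta$ converges weakly to $\M_\theta/|\M_\theta|$.
\end{theorem}

\begin{remark}
Sample a root from $\rho$ and parametrize the circle by normalized quantum length, starting from the root. The limit of $\rho$ has full support and no atoms, and $\M_\theta$ is invariant under shifts of $t$ \cite{BLW}. So this parametrization converges in law to $2\pi\phi$ for the uniform topology.
\end{remark}

A \emph{cylinder function} is a function $F(\rho)=f(\rho(g_1),\dots,\rho(g_j))$ with $f$ and the $g_i$ smooth. Its derivative along a smooth vector field $v$ on $\T$ is the cylinder function
$$\delta_vF=\sum_i\partial_if\cdot\rho(vg_i').$$
The theorem rests on two propositions.

\begin{proposition}{\bf (Integration by parts)}\label{prop:ibp}
We have
\begin{equation}\label{mass}
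\bE|\eta|\to4\pi^2\Big(1+\tau\sum_{n\ne0}\frac1{n^2-\theta^2}\Big).
\end{equation}
Moreover, for every cylinder function $F$ and every smooth $v$,
\begin{equation}\label{ibp}
\sigma^2\,\bE[\delta_vF]+\bE\big[F\,\eta(v'''+\theta^2v')\big]\to0 .
\end{equation}
\end{proposition}

\begin{proposition}{\bf (Cauchy--Schwarz bound)}\label{prop:cs}
For every arc $I$ of length $|I|\le1$ and every $\delta>0$,
$$\bP_\theta\big(\rho(I)\eta(I)<(1-\delta)|I|^2\big)\to0 .$$
\end{proposition}

Relation \eqref{ibp} is the infinitesimal form of \eqref{chvar}, with $\eta$ in place of $\eps\,dx$. Proposition~\ref{prop:cs} says that $\eta\ge\eps\,dx$ in the limit, and the exact value in \eqref{mass} will let us replace one by the other. Proposition~\ref{prop:cs} is proved in Section~\ref{app:cs}.

In the rest of this section, constants $C$ do not depend on $h$. From \eqref{Z} and \eqref{K} we have
\begin{equation}\label{crude}
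Z_s\ge e^{-C/h^2},\qquad \bE\big[(2a_s/\xi-1)^2\big]\to0 .
\end{equation}

\subsection{A degenerate insertion}\label{sec:deg}
Write the points of $\overline\D\setminus\{0\}$ as $e^{iz}$, with $z=x+iy$ in the half-cylinder $\T\times[0,\infty)$, and transport all measures there. The covariance becomes
$$G(z,w)=G_0(z,w)+\im z+\im w,\qquad G_0(z,w)=-\ln\Big|4\sin\frac{z-w}2\,\sin\frac{z-\bar w}2\Big| .$$
Let $p=s+1$, so that $2<p<1/h$ and $A_s=e^{2h\im w}A_p$. Let $q$ be the function equal to $1$ on the boundary and to $2$ in the interior. Set
$$J_z=e^{-hqG_0(z,\cdot)},\qquad M^z=J_z\,(L+A_p).$$
For a measure $M$ with boundary part $L'$ and interior part $A'$, and a bounded function $F$ on $\mathcal P$, define
$$\Phi_F(M)=F\Big(\frac{L'}{|L'|}\Big)|L'|^p\exp\Big(-\frac{m|A'|}{|L'|^2}\Big),\qquad \Psi_F(z)=\frac{\E[\Phi_F(M^z)]}{Z_s}.$$
Up to an explicit function of $y$, $\Psi_F(z)$ is the correlation of $F$ with $e^{-\gamma X(z)/2}$ under $\bP_\theta$. Note the homogeneity $\Phi_F(e^{tq}M)=e^{tp}\Phi_F(M)$.

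By dominated convergence, $\Psi_F$ is continuous up to $y=0$. Also $|\Psi_F|\le\|F\|_\infty\Psi_1$, and $\Psi_1$ depends only on $y$. Since $e^{-hqy}M^z=e^{-hqG(z,\cdot)}(L+A_s)$, the Girsanov theorem at $y=0$ and dominated convergence as $y\to\infty$ give
\begin{equation}\label{ends}
\Psi_F(x)\,dx=\bE[F\,\eta(dx)],\qquad \lim_{y\to\infty}e^{-(\theta+h)y}\Psi_1(y)=Z_{s+1}/Z_s .
\end{equation}

The next two lemmas hold at fixed $h$ and are proved in the Appendix. Let $e_n(x)=e^{-inx}$ and
$$u_n^F(y)=\frac1{2\pi}\int_\T e_n(x)\Psi_F(x+iy)\,dx,\qquad v_z=-i\sum_{k\ge1}e^{ikz}e_k,\qquad W(y)=(1-e^{-2y})^{-2h}.$$

\begin{lemma}{\bf (BPZ equation with a source)}\label{lem:bpz}
For every cylinder function $F$, the function $\Psi_F$ is $C^2$ on $\{y>0\}$ and
$$(\partial_y+i\partial_x-h)^2\Psi_F-\theta^2\Psi_F=2h(\coth y-1)\,\partial_y\Psi_F-4h\,\Psi_{\delta_{v_z}F}(z).$$
\end{lemma}

\begin{lemma}{\bf (Normal derivative)}\label{lem:normal}
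Let $F$ be a cylinder function and $\dot F(x)=\sum_i\partial_if\cdot(g_i(x)-\rho(g_i))$. Then
$$\lim_{y\to0}W(y)\,(u_n^F)'(y)=\frac{h\,\Gamma(1-2h)}{\Gamma(1-h)^2}\int_\T e_n(x)\,\bE\big[(s+1+2a_s)F+\dot F(x)\big]\,dx .$$
\end{lemma}

\subsection{Proof of the integration by parts formula}
By Lemma~\ref{lem:bpz}, the function $u=u_n^F$ solves
\begin{equation}\label{ode}
(\partial_y-n-h)^2u-\theta^2u=2h(\coth y-1)u'-4hS_n,\qquad S_n=-i\sum_{k\ge1}e^{-ky}\,u_{n-k}^{\delta_{e_k}F}.
\end{equation}
Since $W'=-2h(\coth y-1)W$, an equivalent form is
\begin{equation}\label{sys}
(Wu')'=2(n+h)Wu'+W\big(\theta^2-(n+h)^2\big)u-4hWS_n .
\end{equation}
This is a first order linear system for $(u,Wu')$. Its coefficients converge in $L^1_{\rm loc}[0,\infty)$ as $h\to0$.

\medskip
\noindent\emph{Step 1: the total mass.} The function $u=\Psi_1$ solves $u''-2h\coth y\,u'=(\theta^2-h^2)u$. The decaying solution of this equation is
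$$U(y)=e^{-(\theta-h)y}\,{}_2F_1(\theta-h,-h;1+\theta;e^{-2y}).$$
Near $0$ it is the sum of an even analytic solution and a solution of order $y^{1+2h}$. Gauss' connection formula gives
$$U(0)=\frac{\Gamma(1+\theta)\Gamma(1+2h)}{\Gamma(1+h)\Gamma(1+\theta+h)},\qquad -(WU')(0)=\frac{\Gamma(1+\theta)\Gamma(1-2h)}{\Gamma(\theta-h)\Gamma(1-h)}=\theta+O(h).$$
The Wronskian $(2\sinh y)^{-2h}(u'U-uU')$ is constant, and by \eqref{ends} its value at infinity is $2\theta Z_{s+1}/Z_s$. We evaluate it at $0$ with Lemma~\ref{lem:normal}. Set $r=K_{s-1}/K_s$, and use \eqref{Z} and the recurrence $\xi K_{s+1}=\xi K_{s-1}+2sK_s$. We obtain
$$-(WU')(0)\,\Psi_1(0)=2\pi h\big[(\xi r+2s)\Gamma_1-(\xi r+s+1)\Gamma_2\big],$$
where
$$\Gamma_1=\frac{\Gamma(1-\theta-h)}{\Gamma(1-h)\Gamma(1-\theta)},\qquad\Gamma_2=\frac{\Gamma(1-2h)}{\Gamma(1-h)^2}\,U(0).$$
The three numbers $r,\Gamma_1,\Gamma_2$ tend to $1$, and
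$$\frac{\Gamma_1-\Gamma_2}h\to\frac{\Gamma'}\Gamma(1+\theta)-\frac{\Gamma'}\Gamma(1-\theta)=\theta\sum_{n\neq0}\frac1{n^2-\theta^2}.$$
As $hs=\theta$, $h^2\xi\to\tau$ and $\bE|\eta|=2\pi\Psi_1(0)$, this proves \eqref{mass}.

\medskip
\noindent\emph{Step 2: uniform bounds.} We now know that $\Psi_1(0)\le C$ and $|(W\Psi_1')(0)|\le C/h$. Apply Gronwall's lemma to \eqref{sys} on $[0,1]$. On $[1,\infty)$, view \eqref{ode} as an integrable perturbation of an equation with constant coefficients and exponents $h\pm\theta$. This gives
\begin{equation}\label{psi1}
\Psi_1(y)\le C(1+y/h)\ \text{ for }y\le1,\qquad h\Psi_1(y)\le Ce^{(\theta+h)y}\ \text{ for all }y .
\end{equation}
Since $|\delta_{v_z}F|\le C\rho(|v_z|)$ and $|v_z|\le1/(e^y-1)$,
\begin{equation}\label{S1}
|S_n(y)|\le C\,\Psi_1(y)/(e^y-1).
\end{equation}

This bound is not integrable at $0$, so we need a second one. On $[0,1]\subset\T$ we have $G(tx,tx')\le G(x,x')+2\ln\frac1t+C$ for $0<t\le1$. Kahane's inequality and Theorem~\ref{th:exact} then give, for every arc $I$,
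$$\|L(I)\|_{L^p(\P)}\le C|I|^{1-h(p-1)}=C|I|^{1-\theta}.$$
For $y\le1$ we have $J_z(x')|v_z(x')|\le C/|z-x'|$ on $\T$. Summing over dyadic scales, $\|L(J_z|v_z|)\|_{L^p(\P)}\le Cy^{-\theta}$. H\"older's inequality with exponent $p$ and \eqref{crude} now yield
\begin{equation}\label{S2}
|S_n(y)|\le C\,\Psi_1(y)^{1-1/p}Z_s^{-1/p}\,y^{-\theta}\le e^{C/h}y^{-\theta},\qquad y\le1 .
\end{equation}
Use \eqref{S2} below $y_0=e^{-C'/h}$, with $C'$ large, and \eqref{S1} above $y_0$, where $W$ is bounded. We get $\int_0^YW|S_n|\,dy\le C_Y/h$ for every fixed $Y$.

\medskip
\noindent\emph{Step 3: the leading order.} Multiply \eqref{sys} by $h$. By Step 2 the source term tends to $0$ in $L^1_{\rm loc}[0,\infty)$. By Lemma~\ref{lem:normal} and \eqref{crude}, the initial data are
$$hu_n^F(0)=O(h),\qquad h\big(W(u_n^F)'\big)(0)=2\pi\tau\,\bE[F]\,\mathbf 1_{n=0}+o(1).$$
Gronwall's lemma gives, for every cylinder function $F$ and all fixed $n$ and $y$,
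\begin{equation}\label{lead}
hu_n^F(y)=2\pi\tau\,\frac{\sinh\theta y}\theta\,\bE[F]\,\mathbf 1_{n=0}+o(1).
\end{equation}
The functions $\delta_{e_k}F$ are bounded uniformly in $k$, so we may apply this term by term in $S_n$. For $n\ge1$ only $k=n$ survives:
\begin{equation}\label{Slim}
hS_n(y)=-2\pi i\tau\,e^{-ny}\,\frac{\sinh\theta y}\theta\,\bE[\delta_{e_n}F]+o(1).
\end{equation}

\medskip
\noindent\emph{Step 4: Green's formula.} Let $F$ be real, $n\ge1$ and $u=u_n^F$. We integrate \eqref{ode} against
$$\omega(y)=e^{-(n+h)y}\,\frac{\sinh\theta y}\theta,$$
which is annihilated by the adjoint of the left-hand side and satisfies $\omega(0)=0$, $\omega'(0)=1$.

There is no boundary term at infinity. Indeed, $\bar u=u_{-n}^F$ solves \eqref{ode} with $-n$ in place of $n$. The exponents $-n+h\pm\theta$ of that equation are at most $\theta+h-1$, and its source is $O(e^{(\theta+h-1)y})$. Hence $u$ and $u'$ are $O(e^{(\theta+h-1+\delta)y})$ for every $\delta>0$, which is enough because $2\theta<n+1$. At $0$ we have $\omega u'\to0$ by Lemma~\ref{lem:normal}. Therefore
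$$(1+2h)\,u(0)=-2\int_0^\infty\big(\omega\,(\coth y-1)\big)'\,hu\,dy-4\int_0^\infty\omega\,hS_n\,dy .$$
By \eqref{psi1} and \eqref{S1}, both integrands are bounded by $Ce^{-(n+1-2\theta)y}$. The first integral tends to $0$ by \eqref{lead}. For the second, use \eqref{Slim} and $\int_0^\infty e^{-2ny}\sinh^2(\theta y)\,dy=\theta^2/(4n(n^2-\theta^2))$. With \eqref{ends} we find
$$\frac1{2\pi}\bE[F\,\eta(e_n)]=\frac{2\pi i\tau}{n(n^2-\theta^2)}\,\bE[\delta_{e_n}F]+o(1).$$
Since $e_n'''+\theta^2e_n'=in(n^2-\theta^2)e_n$, this is \eqref{ibp} for $v=e_n$. The case $n\le-1$ follows by conjugation, and the case $n=0$ by rotation invariance. Finally, \eqref{mass} allows us to approximate a general $v$ in $C^3$ by trigonometric polynomials. This proves Proposition~\ref{prop:ibp}.\qed

\subsection{Identification of the limit}
\noindent{\it Proof of Theorem~\ref{th:cone}.} We pass to a subsequence along which two limits exist. The law of $\rho$ converges to a law $P$ on $\mathcal P$, with expectation $E$. The measure $F\otimes g\mapsto\bE[F\eta(g)]$, whose mass is bounded by \eqref{mass}, converges to a finite measure $\mathcal C$ on $\mathcal P\times\T$. Both are rotation invariant, so fixed points of $\T$ carry no mass. By \eqref{ibp}, for cylinder functions $F$,
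\begin{equation}\label{ibpC}
\sigma^2E[\delta_vF]=-\int F(\rho)\,(v'''+\theta^2v')(x)\,\mathcal C(d\rho,dx).
\end{equation}
We must show that $P=\M_\theta/|\M_\theta|$. Let $\mathcal D_j$ be the partition of $\T$ into $2^j$ equal arcs, and $I_j(x)$ the arc containing $x$.

\medskip
\noindent\emph{Step 1: a lower bound on $\mathcal C$.} For continuous $F\ge0$ and a small arc $I$, Proposition~\ref{prop:cs} gives $\mathcal C(F\otimes\mathbf 1_I)\ge E[F\,|I|^2/\rho(I)]$; to see this, first truncate $1/\rho(I)$ at a large constant. Sum over the arcs of $\mathcal D_j$ contained in a given dyadic arc and let $j\to\infty$. By Lebesgue differentiation and Fatou's lemma,
$$\mathcal C(d\rho,dx)=P(d\rho)\,\eps(x)\,dx+\mathcal R(d\rho,dx)\qquad\text{with }\mathcal R\ge0 .$$
In particular $E[H]<\infty$.

\medskip
\noindent\emph{Step 2: the two-point function.} Take $F=\rho(\bar e_n)$ and $v=e_n$ in \eqref{ibpC}, so that $\delta_vF=in$. Together with \eqref{mass}, this determines all the Fourier coefficients of the rotation invariant measure $\int\rho(dx')\,\mathcal C(d\rho,dx)$ on $\T^2$. It equals $k(x-x')\,dx\,dx'$, where
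$$k(x)=1+\tau\sum_{n\ne0}\frac{1-e^{inx}}{n^2-\theta^2}.$$
The crucial fact is that $k(x)=1+O(|x|)$. Integrating over $I\times I$ and summing, we get, uniformly in $j$,
\begin{equation}\label{defect}
E\sum_{I\in\mathcal D_j}\Big(\frac{\rho(I)H(I)}{|I|^2}-1\Big)+\int\frac{\rho(I_j(x))}{|I_j(x)|^2}\,\mathcal R(d\rho,dx)\le C .
\end{equation}
Write $\rho=\rho_{\rm ac}+\rho_{\rm sing}$. By Cauchy--Schwarz, $\rho_{\rm ac}(I)H(I)\ge|I|^2$, so every term in \eqref{defect} is nonnegative. We draw two conclusions from Fatou's lemma.

First, the sum is at least $\int\rho_{\rm sing}(dx)/\rho_{\rm ac}(I_j(x))$, and $\rho_{\rm ac}(I_j(x))\to0$. Hence $\rho$ is absolutely continuous $P$-almost surely.

Second, $\liminf_j\rho(I_j(x))/|I_j(x)|^2<\infty$ for $\mathcal R$-almost every $(\rho,x)$. For such a pair $H(I_j(x))$ does not tend to $0$. Hence $\mathcal R$ is carried by $\{H=\infty\}$.

\medskip
\noindent\emph{Step 3: a closed formula.} Let $\chi_t$ be the flow of a real vector field $v$, and let $F_t(\rho)=F((\chi_t)_*\rho)$. Integrating \eqref{ibpC} along the flow gives
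$$\sigma^2E[F_t-F]=-\int_0^t\!\!\int F_{t'}(\rho)\,(v'''+\theta^2v')(x)\,\mathcal C(d\rho,dx)\,dt' .$$
Both sides are finite signed measures applied to $F$, so the identity extends to all bounded measurable $F$. Take $F=F^0\exp(-\int f\eps)$, with $F^0$ a cylinder function and $f>0$ smooth. Every $F_t$ vanishes on $\{H=\infty\}$, so $\mathcal R$ does not contribute. As $E[H]<\infty$, we may differentiate at $t=0$:
\begin{equation}\label{closed}
\sigma^2E\big[\partial_tF_t|_{t=0}\big]=-E\Big[F\int(v'''+\theta^2v')\,\eps\,dx\Big].
\end{equation}
Differentiating \eqref{chvar} shows that $\M_\theta$ satisfies \eqref{closed} too.

\medskip
\noindent\emph{Step 4: the law of $H$.} For $\lambda<\theta^2$, let $P_\lambda$ be the probability measure proportional to $e^{(\lambda-\theta^2)H/2\sigma^2}P$. By \eqref{closed},
$$\sigma^2E_\lambda[\delta_vF^0]=-E_\lambda\Big[F^0\int(v'''+\lambda v')\,\eps\,dx\Big].$$
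As in Step 2, $E_\lambda[\rho(dx')\eps(x)]\,dx=k_\lambda(x-x')\,dx\,dx'$. The function $k_\lambda$ is continuous, its mean is $E_\lambda[H]/4\pi^2$, and its other Fourier coefficients are $-\tau/(n^2-\lambda)$. Since $dP_\lambda/dP$ is bounded, \eqref{defect} gives
$$k_\lambda(0)=\lim_{j\to\infty}2^{-j}\sum_{I\in\mathcal D_j}\frac{E_\lambda[\rho(I)H(I)]}{|I|^2}=1 .$$
Consequently
$$\partial_\lambda\ln E\big[e^{(\lambda-\theta^2)H/2\sigma^2}\big]=\frac{E_\lambda[H]}{2\sigma^2}=\frac1{2\tau}+\sum_{n\ge1}\frac1{n^2-\lambda}=\partial_\lambda\ln|\M_{\sqrt\lambda}| .$$
So $H$ has the same Laplace transform, and the same law, under $P$ and under $\M_\theta/|\M_\theta|$.

\medskip
\noindent\emph{Step 5: the law of $\eps$.} For smooth $T>0$ on $\T$, let
$$F_T=\exp\Big(-\frac1{\sigma^2}\int\big(T+\tfrac{\theta^2}2\big)\eps\,dx\Big),\qquad m_T(x)=E[\eps(x)F_T].$$
Formula \eqref{closed} says that $\int m_T\,(vT'+2v'T-v''')=0$ for all $v$, that is $m_T'''=2Tm_T'+T'm_T$. The solutions of this equation are spanned by products of two solutions of $f''=\frac T2f$. As $T>0$, the latter equation has positive Floquet solutions $f_\pm$ with multipliers $e^{\pm\kappa(T)}$, where $\kappa(T)>0$. Being periodic, $m_T$ is a multiple of $f_+f_-$.

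By variation of constants, the derivative of $\kappa$ in a direction $\dot T$ is a positive multiple of $\int\dot Tf_+f_-$. The derivative of $E[F_T]$ is $-\sigma^{-2}\int\dot Tm_T$. Hence $E[F_T]$ is constant along any smooth path of positive potentials on which $\kappa$ is constant. Such a path joins $T$ to a constant potential: take $c(t)\big((1-t)T+t\big)$ for $t\in[0,1]$, with $c(t)>0$ chosen to keep $\kappa$ fixed. This choice is possible and smooth, because $c\mapsto\kappa(cT)$ increases from $0$ to $\infty$ with positive derivative.

The same argument applies to $\M_\theta$. By Step 4, $F_T$ thus has the same expectation under $P$ and under $\M_\theta/|\M_\theta|$, for all smooth $T>0$. These Laplace functionals determine the law of the measure $\eps\,dx$. Since $\rho=dx/\eps$ by Step 2, the proof is complete.\qed

\section{The Schwarzian limit of the quantum disk}

The value $\theta=1$ requires a separate argument. The limiting theory acquires a non-compact symmetry, the mass of $\M_\theta$ diverges, and $\rho$ can only converge modulo M\"obius transforms.

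\begin{theorem}{\bf (Schwarzian limit)}\label{th:disk}
Let $F$ be a bounded, continuous and M\"obius invariant function on $\mathcal P_0$. In the regime \eqref{regime}, $\nu_{\disk}(F)/Z_{\disk}$ converges to the expectation of $F$ under the Schwarzian measure with parameter $\sigma^2$.
\end{theorem}

We will bound the theory without insertion from below by the theory with a cone angle close to $2\pi$. The constant in this bound is asymptotically sharp, so no upper bound is needed.

\subsection{A quantum Ahlfors lemma}
We return to the coordinates of $\D$. Let $Y$ be a Dirichlet free field, with covariance $\GD(z,w)=\ln|\frac{1-z\bar w}{z-w}|$. Given $\vartheta\in[\frac12,1]$ and a bounded harmonic function $u_0$, set
$$V(dw)=\frac1{\pi h}\,|w|^{2\vartheta-2}(1-|w|^2)^{2h}e^{u_0(w)}\,\wick{\gamma Y}\,d^2w .$$
Let $\mathbb Q$ be the probability measure proportional to $e^{-|V|}\P$. Define the functions $n$ and $u$ by
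$$n(w)\,d^2w=\pi h\,\E_{\mathbb Q}[V(dw)],\qquad u=u_0-\frac4\pi\int\GD(\cdot,w)\,n(w)\,d^2w .$$

\begin{lemma}\label{lem:ahlfors}
There are absolute constants $C,h_0>0$ such that $u(0)\le2\ln\vartheta+Ch$ for all $h\le h_0$.
\end{lemma}

\begin{proof}
Write $G_z=\GD(z,\cdot)$. By the Girsanov theorem,
\begin{equation}\label{nz}
n(z)=|z|^{2\vartheta-2}(1-|z|^2)^{2h}e^{u_0(z)}\,\frac{\E[e^{-V(e^{4hG_z})}]}{\E[e^{-|V|}]}.
\end{equation}
So $n(z)=O(1/|z|)$, the function $u$ is bounded and continuous, and $\Delta u=8n$. We compare $n$ with
$$\Lambda(z)=|z|^{2\vartheta-2}(1-|z|^2)^{2h}e^{u(z)}.$$

\emph{Upper bound.} For bounded $f$, the function $t\mapsto\ln\E[e^{-V(e^{tf})}]$ is concave. Indeed, for finite dimensional approximations of $Y$, the quantity $V(e^{tf})$ is jointly convex in $(t,Y)$ and Pr\'ekopa's theorem \cite{Pre} applies. Bound this function by its tangent at $0$ and let $f$ increase to $G_z$. By \eqref{nz}, $n\le\Lambda$.

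\emph{Lower bound.} Let $Y_1$ be the average of $Y$ on the circle $\{G_z=1\}$ for the harmonic measure from $z$. It has variance $1$ and covariance $G_z\wedge1$ with $Y$. Put $f=4h(G_z-1)_+$. By the Girsanov theorem, the ratio in \eqref{nz} equals $\E_{\mathbb Q}[\exp(\gamma Y_1-2h-V(e^f-1))]$. Gaussian integration by parts gives $\gamma\E_{\mathbb Q}[Y_1]=-\frac4\pi\int(G_z\wedge1)\,n$. Jensen's inequality then yields
\begin{equation}\label{lower}
n(z)\ge\Lambda(z)\exp\Big(-2h-\frac1{\pi h}\int(e^f-1-f)\,n\Big).
\end{equation}

\emph{Maximum principle.} Let $\lambda(z)=\vartheta^2|z|^{2\vartheta-2}(1-|z|^{2\vartheta})^{-2}$. It decreases with $\vartheta$, so
$$(1-|z|^2)^{-2}\le\lambda(z)\le\frac1{4|z|(1-|z|)^2}.$$
The function $\Lambda/\lambda$ is continuous and tends to $0$ at $\partial\D$. Let $R$ be its maximum. The function $f$ is supported in a hyperbolic ball of fixed radius, so $\int(e^f-1-f)\lambda\le Ch^2$ uniformly in $z$. Since $n\le R\lambda$, \eqref{lower} gives $n\ge\Lambda e^{-Ch(1+R)}$. Therefore, in the sense of distributions on $\D$,
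$$\Delta\ln\frac\Lambda\lambda=8n-\frac{8h}{(1-|z|^2)^2}-8\lambda\ge8\lambda\Big(\frac\Lambda\lambda e^{-Ch(1+R)}-1-h\Big).$$
The right-hand side cannot be positive near a maximum point. Hence
\begin{equation}\label{dich}
Re^{-Ch(1+R)}\le1+h .
\end{equation}
For small $h$ this excludes $R=2$. Now replace $u_0$ by $u_0-t$, with $t\ge0$. By \eqref{nz} and dominated convergence, $u$ depends continuously on $t$ in the uniform norm, and so does $R$. Moreover $R\to0$ as $t\to\infty$. Thus $R<2$ for all $t$, and \eqref{dich} gives $R\le(1+h)e^{3Ch}$. Finally $\Lambda/\lambda=e^{u(0)}/\vartheta^2$ at the origin.
\end{proof}

Let $s_0=1/h+1$, which is the value of $s$ without insertion. Formula \eqref{nus} still defines a positive measure $\nu_{s_0}$.

\begin{proposition}\label{prop:dom}
Let $\theta\in[\frac23,1)$ and $s=\theta/h$. For small $h$ and every measurable $F\ge0$ on $\mathcal P$,
$$\frac{\Gamma(s)}{D^s}\,\nu_s(F)\le e^{C(1-\theta+h)}\,\frac{\Gamma(s_0)}{D^{s_0}}\,\nu_{s_0}(F),$$
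where $C$ is an absolute constant.
\end{proposition}

The normalization is suggested by the one-point function predicted in \cite{ZZ} for the pseudosphere. That formula is not used in the proof.

\begin{proof}
Decompose $X=Y+X_\partial$, where $X_\partial$ is the harmonic extension of the boundary values. The two terms are independent, $X_\partial(0)=0$, and $L$ is a function of $X_\partial$. Given $X_\partial$ and for $t\in[s,s_0]$, we have $a_t=|V|$ with
$$\vartheta=h(t-1)\in[\tfrac12,1],\qquad u_0=\gamma X_\partial+\ln(\pi hm/|L|^2).$$
Replace $u_0$ for the moment by the bounded function $u_0(r\,\cdot)$, with $r<1$, and let $\mathcal W(t)=\E[e^{-|V|}\,|\,X_\partial]$. Lemma~\ref{lem:ahlfors} gives
$$\partial_t\ln\big(|L|^t\mathcal W(t)\big)=\ln|L|+\frac2\pi\int\GD(0,\cdot)\,n=\frac{\ln(\pi hm)-u(0)}2\ge\ln\frac{\sqrt{\pi hm}}{h(t-1)}-Ch .$$
Now $\sqrt{\pi hm}=hD(1+O(h))$ and $\Gamma'(t)/\Gamma(t)=\ln(t-1)+O(h)$. So the logarithmic derivative of $|L|^t\mathcal W(t)\Gamma(t)D^{-t}$ is at least $-Ch$. Integrate this from $s$ to $s_0$.

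It remains to let $r\to1$. Since $\E[e^{\gamma X_\partial(rw)}]\le(1-|w|^2)^{-4h}$, dominated convergence shows that $|L|^2|V|$ tends to $m|A_t|$ in $L^1(\P)$. Hence $\mathcal W(t)\to\E[e^{-a_t}|X_\partial]$ in probability, and the inequality passes to the limit. Multiply it by $F$ and take expectations.
\end{proof}

\subsection{Proof of Theorem~\ref{th:disk}}
We may assume $0\le F\le1$. The conformal barycenter $\beta:\mathcal P_0\to\D$ is continuous and commutes with M\"obius transforms \cite{DE}. Write $d{\rm vol}=(1-|w|^2)^{-2}d^2w$. Choose a continuous radial function $g_0\ge0$, with compact support in $\D$ and $\int g_0\,d{\rm vol}=1$, and set $g=g_0\circ\beta$. Then
\begin{equation}\label{gauge}
\int g((\psi_w)_*\rho)\,d{\rm vol}(w)=1\qquad\text{for all }\rho\in\mathcal P_0 .
\end{equation}
In particular, the Schwarzian expectation of $F$ is $\M_1(Fg)/\M_1(g)$.

\medskip
\noindent\emph{The Liouville side.} Insert $1=\int A(dw)/|A|$ in $\nu_{s_0}(Fg)$ and apply the Girsanov theorem at $w$. By \eqref{cov} at fixed boundary length, and then \eqref{gauge},
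$$\nu_{s_0}(Fg)=\int\nu_{\disk}\big(F\,g((\psi_w)_*\rho)\big)\,d{\rm vol}(w)=\nu_{\disk}(F).$$
Proposition~\ref{prop:dom} and \eqref{Z} thus give, for $\theta\in[\frac23,1)$,
$$\frac{\nu_{\disk}(F)}{Z_{\disk}}\ge e^{-C(1-\theta+h)}\,\frac{h^2D}{2(1-h)}\,\Gamma(1-\theta)\,\frac{K_{\theta/h}}{K_{1/h}}\,\bE_\theta[Fg].$$
By \eqref{K} and Theorem~\ref{th:cone},
\begin{equation}\label{liminf}
\liminf\frac{\nu_{\disk}(F)}{Z_{\disk}}\ge e^{-C(1-\theta)-(1-\theta^2)/2\tau}\,\frac{\pi\tau}2\,\Gamma(1-\theta)\,\frac{\M_\theta(Fg)}{|\M_\theta|}.
\end{equation}

\medskip
\noindent\emph{The Schwarzian side.} We have $\M_\theta=e^{-tH}\M_1$ with $t=(1-\theta^2)/2\sigma^2$. By \eqref{gauge} and the invariance of $\M_1$,
$$|\M_\theta|=\M_1\Big(g\int\exp\Big(-t\int_\T|\psi_w'|^2\eps\,dx\Big)\,d{\rm vol}(w)\Big).$$
Let $c=\frac{1+|w|^2}{1-|w|^2}$. Then $d{\rm vol}=\frac14\,dc\,d\arg w$, and the integral of $|\psi_w'(e^{ix})|^2$ over $x$, or over $\arg w$, equals $2\pi c$. By Jensen's inequality, the integral over $w$ is at most
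$$\frac14\int_\T\int_1^\infty e^{-2\pi tc\,\eps(x)}\,dc\,dx\le\frac1{8\pi t}\int_\T\frac{dx}\eps=\frac{\pi\tau}{1-\theta^2}.$$
Hence $|\M_\theta|\le\pi\tau\M_1(g)/(1-\theta^2)$.

Insert this bound in \eqref{liminf} and let $\theta\to1$. Since $\frac12(1-\theta^2)\Gamma(1-\theta)\to1$, monotone convergence gives
$$\liminf\frac{\nu_{\disk}(F)}{Z_{\disk}}\ge\frac{\M_1(Fg)}{\M_1(g)}.$$
The same inequality for $1-F$ completes the proof.\qed

\section{A conjecture on boundary operators}

Our theorems give the limit law of any continuous function of the boundary parametrization, for instance the cross-ratio of four points at prescribed quantum distances along the boundary. The bilocal observables of Schwarzian theory also involve powers of $\phi'$, which are not continuous for our topology. In \cite{MT} they are matched with boundary vertex operators. We do not prove this matching. We expect it to take the following form.

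\begin{conjecture}
Let $\Delta\in\R$. Under $\bP_\theta$ and in the regime \eqref{regime}, the measure $|L|^{\Delta-1}\wick{(1-\Delta)\gamma X/2}\,dx$ converges in law to $\eps^{\Delta-1}dx$, jointly with $\rho$.
\end{conjecture}

The case $\Delta=0$ is Theorem~\ref{th:cone}.

\section{Appendix}

In the first two subsections we use the notation of Section~\ref{sec:deg}. The parameter $h$ is fixed and small, and constants may depend on it. We write $\Phi=\Phi_F$, and $\partial_A\Phi$ for its derivative with respect to $|A'|$, so that $|\partial_A\Phi|\le C|L'|^{p-2}$. We will use that
\begin{equation}\label{integ}
\E\big[|L|^{p-2}|A_s|\big]<\infty .
\end{equation}
On $\{\im w\le1\}$ we have $A_s\le CA_p$, and this follows from Theorem~\ref{th:exact}. On $\{\im w\ge1\}$ it follows from the Girsanov theorem, because a shift at $w$ changes $L$ by a bounded factor and $\E|A_s|<\infty$.

\subsection{Proof of Lemma~\ref{lem:bpz}}
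Fix $z$ with $y>0$. For complex $u$, let $v(u)=\frac12\cot\frac{z-u}2$ and $\tilde v(u)=\frac12\cot\frac{\bar z-u}2$. The addition formula for the cotangent gives
\begin{equation}\label{cot}
\big(v(u_1)-v(u_2)\big)\tfrac12\cot\tfrac{u_1-u_2}2=\tfrac14+v(u_1)v(u_2),\qquad v\tilde v=\tfrac12\cot(iy)(\tilde v-v)-\tfrac14 .
\end{equation}
For a function $f$ of $u$, let $\Sigma f$ be equal to $f(x)$ on the boundary and to $f(w)+f(\bar w)$ in the interior. Put $b=\Sigma v$ and $\tilde b=\Sigma\tilde v$. Let $V$ be the complex vector field equal to $v(x)\partial_x$ on the boundary and to $v(w)\partial_w+v(\bar w)\partial_{\bar w}$ in the interior. Then
$${\rm div}\,V=\Sigma v',\qquad\partial_z\ln J_z=hb,\qquad\partial_{\bar z}\ln J_z=h\tilde b,\qquad V\ln J_z=-h\Sigma(v^2+v\tilde v).$$
We denote by $\{f\}$ and $\{f_1,f_2\}$ the derivatives
$$\{f\}=Z_s^{-1}\,\E\big[\partial_t\Phi(e^{tf}M^z)|_{0}\big],\qquad\{f_1,f_2\}=Z_s^{-1}\,\E\big[\partial_{t_1}\partial_{t_2}\Phi(e^{t_1f_1+t_2f_2}M^z)|_{0}\big].$$
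For bounded functions the integrands are $O(|L|^p)$. By homogeneity, $\{q\}=p\Psi_F$ and $\{q,f\}=p\{f\}$.

\medskip
\noindent\emph{Derivatives of $\Psi_F$.} Near $w=z$, the first and second derivatives of $J_z(w)$ in $z$ and $\bar z$ are $O(|w-z|^{2h-1})$ and $O(|w-z|^{2h-2})$. On compact sets of the interior and for $0\le r\le p$, the Girsanov theorem gives
\begin{equation}\label{local}
\E[|L|^rA(dw)]\le C\,d^2w,\qquad \E[|L|^rA(dw_1)A(dw_2)]\le C|w_1-w_2|^{-4h}d^2w_1d^2w_2 .
\end{equation}
So these singularities are integrable, locally uniformly in $z$. Thus $\Psi_F$ is $C^2$, and
\begin{equation}\label{der}
\partial_z\Psi_F=h\{b\},\qquad\partial_{\bar z}\Psi_F=h\{\tilde b\},\qquad\partial_z^2\Psi_F=h^2\{b,b\}-h\{\Sigma v'\}.
\end{equation}

\medskip
\noindent\emph{A Ward identity with a cutoff.} In $\Phi$, replace $|A'|$ by $A'(\zeta)$, where $0\le\zeta\le1$ is smooth with compact support in the interior, away from $z$. This preserves homogeneity and the bounds above. Now $\Phi=\varphi(M(f_1),\dots,M(f_j))$, where each $f_i$ is either $\zeta$ or a smooth function on the boundary. The intensity of $M^z$ is $\varrho=J_z\varrho_0$, with $\varrho_0=1$ on the boundary and
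$$\varrho_0(w)=e^{2h(2-p)\im w}(2\sinh\im w)^{-2h}$$
in the interior.

Extend $X$ to the whole cylinder by reflection and mollify it at scale $\delta$. Let $G_\delta$ be the new covariance, and define $M^z$ from the new field. By the Girsanov theorem,
$$\mathcal K_i(w):=\E\big[\wick{\gamma qX_\delta/2}(w)\,\partial_i\varphi\big]$$
is the expectation of $\partial_i\varphi$ at the measure $e^{hq(w)qG_\delta(w,\cdot)}M^z$. Expand the identity $\sum_i\int{\rm div}(f_i\varrho\mathcal K_iV)=0$, where the integral is over the boundary or the interior according to $f_i$. After symmetrization we get
\begin{equation}\label{ward}
\sum_i\frac{\E[\partial_i\varphi\,M^z(Vf_i)]}{Z_s}+\{\Sigma v'+V\ln\varrho\}+\frac h2\sum_{i,i'}\frac{\E\big[\partial_i\partial_{i'}\varphi\iint\mathcal G\,f_i(w_1)f_{i'}(w_2)\,dM^zdM^z\big]}{Z_s}=0,
\end{equation}
where $\mathcal G=q(w_1)q(w_2)(V_{w_1}+V_{w_2})G_\delta(w_1,w_2)$.

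The singular part of $G_\delta$ is a function of $w_1-w_2$ with gradient $O(1/|w_1-w_2|)$, and $V$ is Lipschitz on the supports of the $f_i$. So $\mathcal G$ is bounded uniformly in $\delta$, and it converges locally uniformly off the diagonal. The chaos has no atoms, and $|L|^p$ is uniformly integrable along the mollification because $p<1/h$. Hence \eqref{ward} holds for $\delta=0$.

Let $d=q\,V(\im w)$, which vanishes on the boundary. By \eqref{cot}, the limiting kernel is
$$\mathcal G=-\tfrac12\,q\otimes q-2\,b\otimes b+d\otimes q+q\otimes d .$$
A kernel $f\otimes f'$ contributes $\{f,f'\}-\{ff'\}$ to the double sum in \eqref{ward}. The last term of \eqref{ward} is therefore
$$h\Big(-\frac{p^2}4\Psi_F-\{b,b\}+\Big\{\frac{q^2}4+b^2+(p-2)d\Big\}\Big).$$
In the interior, \eqref{cot} gives $V\ln\varrho_0=h(2-p)d-2h\big(\frac14+v(w)v(\bar w)\big)$. Checking the boundary and the interior separately, we find
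$$V\ln\varrho+h\Big(\frac{q^2}4+b^2+(p-2)d\Big)=\frac{hq}4-h\Sigma(v\tilde v)=\frac{hq}2-\frac h2\cot(iy)(\tilde b-b).$$
Thus \eqref{ward} becomes
\begin{equation}\label{ward2}
\Psi_{\delta_vF}+\{\Sigma v'\}-h\{b,b\}-\frac{hp(p-2)}4\Psi_F-\frac h2\cot(iy)\{\tilde b-b\}=-\frac{\E[\partial_A\Phi\,M^z(V\zeta)]}{Z_s}.
\end{equation}

\medskip
\noindent\emph{Removing the cutoff.} Let $\zeta$ increase to $1$, with three transition regions: $\im w\asymp\delta$, a band of width one at height $1/\delta$, and $|w-z|\asymp\delta$. In the first two, take $\zeta$ to depend only on $\im w$. There $V\zeta$ is bounded, since $V$ is bounded and $V(\im w)=O(\im w)$. Their contribution to the right-hand side of \eqref{ward2} vanishes by \eqref{integ}. In the third region $J_z|V\zeta|\le C\delta^{2h-2}$, so its contribution is $O(\delta^{2h})$ by \eqref{local}. The left-hand side converges by dominated convergence.

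We have $4\partial_z^2=-(\partial_y+i\partial_x)^2$, $\cot(iy)(\partial_{\bar z}-\partial_z)=\coth y\,\partial_y$ and $h^2p(p-2)=\theta^2-h^2$. With \eqref{der} we obtain
$$(\partial_y+i\partial_x)^2\Psi_F-2h\coth y\,\partial_y\Psi_F-(\theta^2-h^2)\Psi_F=-4h\Psi_{\delta_vF}.$$
Finally $v=v_z-\frac i2$ on $\T$, and $\Psi_{\delta_1F}=\partial_x\Psi_F$ by rotation invariance. This gives the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:normal}}
Let $y\le1$. The derivative $Z_s\partial_y\Psi_F$ is the sum of an interior term and a boundary term.

The interior term is $\E[\partial_A\Phi(M^z)\,A_p(\partial_yJ_z)]$. Let $r=|x-w|$, and suppose first that $\im w\le5$. If $r\le4y$, then $|\partial_yJ_z(w)|\le Cy^{2h}|z-w|^{2h-1}$. If $r>4y$, then $|\partial_yJ_z(w)|\le Cyr^{4h-2}$, because $J_z(w)$ is even in $y$. For the same reason $|\partial_yJ_z(w)|\le Cye^{2h\im w}$ when $\im w>5$. In all cases,
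$$\int_\T|\partial_yJ_z(w)|\,dx\le Cy^{4h}e^{2h\im w}.$$
By \eqref{integ}, this term contributes $O(y^{4h})$ to $(u_n^F)'$. It is negligible, since $W(y)\sim(2y)^{-2h}$.

The derivative of $\Phi$ in the direction of a Dirac mass at $x'\in\T$ is
$$\partial_{x'}^L\Phi=|L'|^se^{-a}\big((s+1+2a)F+\dot F(x')\big),\qquad a=m|A'|/|L'|^2,$$
which is $O(|L'|^s)$. By the Girsanov theorem, the boundary term equals
$$\int_\T\partial_yJ_z(x')\,\mathcal K(z,x')\,dx',\qquad\mathcal K(z,x')=\E\big[\partial_{x'}^L\Phi\big(e^{hqG(x',\cdot)}M^z\big)\big].$$
The function $\mathcal K$ is bounded and continuous. To see this, rotate $x'$ to $0$ and use dominated convergence, noting that $\E[L(e^{hG(0,\cdot)})^s]=\E|L|^{s+1}/2\pi$ is finite. When $z=x'$, the measure inside $\mathcal K$ is $L+A_s$. So
$$\mathcal K(x',x')=Z_s\,\bE\big[(s+1+2a_s)F+\dot F(x')\big].$$

It remains to observe that $J_z(x')=(2\cosh y-2\cos(x-x'))^h$. As $y\to0$, the positive kernel $W(y)\partial_yJ_z(x')$ concentrates at $x'=x$, and its mass tends to
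$$2^{1-2h}h\int_\R(1+t^2)^{h-1}dt=\frac{2\pi h\,\Gamma(1-2h)}{\Gamma(1-h)^2}.$$
The lemma follows.\qed

\subsection{Proof of Proposition~\ref{prop:cs}}\label{app:cs}
Here constants are again independent of $h$. Note that $\rho(I)\eta(I)=L(I)N(I)$. Choose $r>1$ with $r\theta<1$. By H\"older's inequality, Theorem~\ref{th:exact} and \eqref{crude}, every event $\mathcal B$ satisfies $\bP_\theta(\mathcal B)\le e^{C/h^2}\P(\mathcal B)^{1-1/r}$. It is therefore enough to show, for each $\delta\in(0,\frac13)$ and small $h$, that
\begin{equation}\label{goal}
\P\big(\sqrt{L(I)N(I)}<(1-3\delta)|I|\big)\le e^{-h^{-3}/2}.
\end{equation}
We prove this for the finite Fourier truncations of the boundary field, uniformly in the truncation. Martingale convergence then gives \eqref{goal}. The truncated covariances are bounded by $2\ln\frac1{|x-x'|}+C$ on $I\times I$.

Cut $I$ into $k=\lceil h^{-4}\rceil$ equal arcs $J$. For a positive measure $M$ and a smooth function $f$, set
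$$\mathcal E_J(M)=\iint_{J^2}\ln\frac{2|J|}{|x-x'|}\,dM\,dM,\qquad[f]_J^2=\iint_{J^2}\frac{|f(x)-f(x')|^2}{|x-x'|^2}\,dx\,dx' .$$
If $f_J$ is the mean of $f$ on $J$, then
\begin{equation}\label{dual}
\Big|\int_J(f-f_J)\,dM\Big|\le C\,[f]_J\,\mathcal E_J(M)^{1/2}.
\end{equation}
Indeed, by scaling we may take $J=[0,1]$. Then $f-f_J$ has an extension to $\R$ whose $H^{1/2}$ norm is at most $C[f]_J$, and the $H^{-1/2}$ norm of $M|_J$ is at most $C\mathcal E_J(M)^{1/2}$.

Call $J$ \emph{good} if $M(J)\ge(1-\delta)|J|$ and $\mathcal E_J(M)\le h^{-1/2}|J|^2$ for both $M=L$ and $M=N$. Since $|J|^{-2h}\to1$, the variance of $M(J)/|J|$ tends to $0$, and $\E[\mathcal E_J(M)]\le C|J|^2$. So each arc is good with probability $1-o(1)$. For small $h$, the event $\mathcal B_0$ that at most $\delta k$ arcs are not good has probability at least $\frac12$.

By the Gaussian isoperimetric inequality, outside an event of probability $e^{-h^{-3}/2}$ the field can be written as $X'+f$, where $X'\in\mathcal B_0$ and $f$ has Cameron--Martin norm at most $h^{-3/2}$. This norm is a multiple of the $H^{1/2}(\T)$ seminorm, so $\sum_J[f]_J^2\le Ch^{-3}=o(k)$. Thus all but $(\delta+o(1))k$ arcs are good for $X'$ and satisfy $[f]_J\le1$. On such an arc, apply Jensen's inequality to $\int_Je^{\pm\gamma f/2}dM$ and use \eqref{dual}. The factors $e^{\pm\gamma f_J/2}$ cancel in the product, and
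$$L(J)N(J)\ge(1-\delta)^2|J|^2e^{-C\gamma h^{-1/4}}=(1-\delta-o(1))^2|J|^2 .$$
Finally $\sqrt{L(I)N(I)}\ge\sum_J\sqrt{L(J)N(J)}$ by Cauchy--Schwarz, and \eqref{goal} follows.\qed

\begin{thebibliography}{99}
\bibitem{Ahl} L. Ahlfors, An extension of Schwarz's lemma, \emph{Trans. Amer. Math. Soc.} 43 (1938).
\bibitem{Ang} M. Ang, JT gravity as a conformal scaling limit of random flat combinatorial disks, arXiv:2610.40645.
\bibitem{AHS} M. Ang, N. Holden, X. Sun, Integrability of SLE via conformal welding of random surfaces, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{ARS} M. Ang, G. Remy, X. Sun, FZZ formula of boundary Liouville CFT via conformal welding, arXiv:2104.09478.
\bibitem{BLW} R. Bauerschmidt, I. Losev, P. Wildemann, Probabilistic definition of the Schwarzian field theory, arXiv:2406.17068.
\bibitem{BS} V. Belokurov, E. Shavgulidze, Exact solution of the Schwarzian theory, \emph{Phys. Rev. D} 96 (2017).
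\bibitem{BMY} A. Blommaert, T. Mertens, S. Yao, The q-Schwarzian and Liouville gravity, arXiv:2312.00871.
\bibitem{Cer1} B. Cercl\'e, Unit boundary length quantum disk: a study of two different perspectives and their equivalence, arXiv:1912.08012.
\bibitem{Cer3} B. Cercl\'e, Higher equations of motion for boundary Liouville conformal field theory from the Ward identities, arXiv:2401.13271.
\bibitem{Cer2} B. Cercl\'e, Around the semi-classical limit of boundary Liouville conformal field theory, arXiv:2512.01430.
\bibitem{DE} A. Douady, C. Earle, Conformally natural extension of homeomorphisms of the circle, \emph{Acta Math.} 157 (1986).
\bibitem{DMS} B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity as a mating of trees, \emph{Ast\'erisque} 427 (2021).
\bibitem{FT} Y. Fan, Z. Tu, The semiclassical limit of unit-area quantum disks, arXiv:2610.02436.
\bibitem{HRV} Y. Huang, R. Rhodes, V. Vargas, Liouville quantum gravity on the unit disk, arXiv:1502.04343.
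\bibitem{KRV} A. Kupiainen, R. Rhodes, V. Vargas, Local conformal structure of Liouville quantum gravity, \emph{Comm. Math. Phys.} 371 (2019).
\bibitem{LRV} H. Lacoin, R. Rhodes, V. Vargas, The semiclassical limit of Liouville conformal field theory, \emph{Ann. Fac. Sci. Toulouse Math.} 31 (2022).
\bibitem{MT2} T. Mertens, G. Turiaci, Defects in Jackiw--Teitelboim quantum gravity, arXiv:1904.05228.
\bibitem{MT} T. Mertens, G. Turiaci, Liouville quantum gravity: holography, JT and matrices, arXiv:2006.07072.
\bibitem{MTV} T. Mertens, G. Turiaci, H. Verlinde, Solving the Schwarzian via the conformal bootstrap, arXiv:1705.08408.
\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973).
\bibitem{Remy} G. Remy, The Fyodorov--Bouchaud formula and Liouville conformal field theory, \emph{Duke Math. J.} 169 (2020).
\bibitem{RV} R. Rhodes, V. Vargas, Gaussian multiplicative chaos and applications: a review, \emph{Probab. Surv.} 11 (2014).
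\bibitem{SSS} P. Saad, S. Shenker, D. Stanford, JT gravity as a matrix integral, arXiv:1903.11115.
\bibitem{SW} D. Stanford, E. Witten, Fermionic localization of the Schwarzian theory, arXiv:1703.04612.
\bibitem{ST} K. Suzuki, T. Takayanagi, JT gravity limit of Liouville CFT and matrix model, arXiv:2108.12096.
\bibitem{ZZ} A. Zamolodchikov, Al. Zamolodchikov, Liouville field theory on a pseudosphere, arXiv:hep-th/0101152.
\end{thebibliography}

\end{document}
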